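\documentclass[11pt,a4paper]{amsart}
\usepackage{times,a4wide}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
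\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\tT}{\widetilde{\TT}}
\newcommand{\rhobar}{\overline{\rho}}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field unramified at $p$. We consider Hilbert modular forms of level prime to $p$ and of partial weight $1$, whose weights are at most $p-4$ and are not all equal to $1$ above any prime dividing $p$. Under the Taylor--Wiles hypothesis, we show that the Galois representation valued in the mod $p^n$ Hecke algebra is crystalline with the predicted irregular Hodge--Tate weights, and that the Hecke action on coherent cohomology factors through this algebra in every degree. No nilpotent ideal is discarded. If the residual representation is unobstructed at the primes dividing the level, then the Hecke algebra is the universal crystalline deformation ring. The main new tools are a form of weight shifting valid in all cohomological degrees and a doubling argument for crystalline periods.
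\end{abstract}

\title{Crystallinity of partial weight $1$ Hilbert Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

An $R=\TT$ theorem identifies a Hecke algebra with a ring classifying Galois representations with prescribed local behaviour. In irregular weight the Hecke algebra can have $p$-power torsion, which characteristic $0$ does not see. Calegari and Geraghty \cite{CG} proved an $R=\TT$ theorem accounting for this torsion for elliptic modular forms of weight $1$. They also devised a patching method for situations in which the cohomology is spread over $\ell_0+1$ degrees. It requires local-global compatibility at $p$ for torsion classes in all of these degrees, which they left as a conjecture.

Over a totally real field $F$, Galois representations are attached to torsion classes in the coherent cohomology of Hilbert modular varieties by Emerton--Reduzzi--Xiao \cite{ERX1}. In parallel weight $1$ they should be unramified at $p$. Deo, Dimitrov and Wiese \cite{DDW} prove this for the cuspidal Hecke algebra in degree $0$ and deduce a surjection $R\twoheadrightarrow\TT$, while \cite{ERX2} treats all degrees in certain cases with $F$ quadratic. When only some of the weights above a prime $\fp\mid p$ equal $1$, the representations should be crystalline with repeated Hodge--Tate weights. The known results on torsion classes then concern characteristic $p$ and degree $0$. Extending work of Diamond--Sasaki \cite{DS} and Wiersema, Kansal--Levin--Savitt \cite{KLS} show that the representation attached to a mod $p$ eigenform with weights at most $p+1$ has a crystalline lift of the expected weight. They assume a compatibility in regular weights, announced by D.~Yang and S.~Yang for inert $p$, and under a further hypothesis they treat the mod $p$ Hecke algebra.

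This article establishes local-global compatibility in the latter situation modulo all powers of $p$ and in all degrees, and derives an integral $R=\TT$ theorem for arbitrary $\ell_0$.

Assume that $p$ is unramified in $F$, and let $\Sigma=\coprod_{\fp\mid p}\Sigma_\fp$ be the set of embeddings of $F$ in a large finite extension $E$ of $\QQ_p$, with integers $\cO$ and residue field $\FF$. Fix $\kappa=(a,b)\in\ZZ^\Sigma\times\ZZ^\Sigma$ with $w=a_\sigma+b_\sigma$ independent of $\sigma$. It determines a line bundle $\cL^\kappa$ whose sections are Hilbert modular forms of weight $k_\sigma=a_\sigma-b_\sigma+1$. Put $J=\{\sigma\mid k_\sigma=1\}$ and $\ell_0=|J|$. We assume throughout that
\begin{equation}\label{eq:W}
\text{every $k_\sigma$ is odd,}\qquad 1\leqslant k_\sigma\leqslant p-4,\qquad \Sigma_\fp\not\subset J\ \text{ for all }\fp\mid p.
\end{equation}
The first condition is automatic if $\ell_0>0$, and together they force $p\geqslant7$.

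Let $\fn$ be any ideal prime to $p$ and let $S$ be the set of its prime factors. Let $\rhobar:\rG_F\to\GL_2(\FF)$ be totally odd, unramified outside $\fn p$, and \emph{absolutely irreducible on $\rG_{F(\zeta_p)}$}. It defines a maximal ideal $\fm$ of $\HH=\cO[T_\fq,S_\fq]_{\fq\nmid\fn p}$. We write $\RG(U_1(\fn),\cL^\kappa)$ for cuspidal coherent cohomology (see \S\ref{ss:bundles}) and $S_\kappa(\fn,E/\cO)$ for the module of Katz cuspforms with torsion coefficients, and we put
\[\TT_\fm=\mathrm{im}\big(\HH\to\End_\cO(S_\kappa(\fn,E/\cO)_\fm)\big).\]
If $\TT_\fm\neq0$, there is a lift $\rho_\fm:\rG_F\to\GL_2(\TT_\fm)$ of $\rhobar$, unramified outside $\fn p$, such that $\rho_\fm(\Frob_\fq)$ has trace $T_\fq$ and determinant $\Nm(\fq)S_\fq$. We call a lift of $\rhobar$ \emph{crystalline of weight $\kappa$} if for each $\fp\mid p$ its restriction to $\rG_{F_\fp}$ factors through Kisin's crystalline lifting ring with Hodge--Tate weights $\{a_\sigma,b_\sigma\}_{\sigma\in\Sigma_\fp}$.

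\begin{thm}\label{thm:main}
Suppose that $\rH^j(U_1(\fn),\cL^\kappa_\FF)_\fm\neq0$ for some $j$.
\begin{enumerate}[(i)]
\item This group is non-zero precisely when $0\leqslant j\leqslant\ell_0$.
\item The action of $\HH$ on $\RG(U_1(\fn),\cL^\kappa)_\fm$ in the derived category of $\cO$-modules factors through $\TT_\fm$. Hence so does its action on cohomology modulo $p^n$, for all $n$ and in all degrees.
\item The representation $\rho_\fm$ is crystalline of weight $\kappa$. For $\fp\mid p$, the operator $T_\fp$ acts on $S_\kappa(\fn,E/\cO)_\fm$ as the trace of the normalised crystalline Frobenius, so that $T_\fp\in\TT_\fm$.
\end{enumerate}
\end{thm}

Let $R^{S,\kappa}_{\rhobar}$ classify the deformations of $\rhobar$ which are unramified outside $\fn p$ and crystalline of weight~$\kappa$. Theorem~\ref{thm:main} provides a surjection $R^{S,\kappa}_{\rhobar}\twoheadrightarrow\TT_\fm$.

\begin{thm}\label{thm:RT}
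Suppose in addition that $\rH^2(\rG_{F_\fq},\ad\rhobar)=0$ for all $\fq\in S$. Then
\[R^{S,\kappa}_{\rhobar}\xrightarrow{\ \sim\ }\TT_\fm,\]
and the Pontryagin dual of $S_\kappa(\fn,E/\cO)_\fm$ is free over this ring.
\end{thm}

The condition at $\fq$ holds, for instance, if $\Nm(\fq)\not\equiv\pm1\pmod p$ and inertia at $\fq$ does not act on $\rhobar$ by scalars. Theorem~\ref{thm:RT} implies that $R^{S,\kappa}_{\rhobar}$ is finite over $\cO$ and that each of its $\overline{\QQ}_p$-points comes from a classical Hilbert cuspform of weight $k$.

The proof first shows that the patched Hecke algebra has no $p$-torsion, and then studies its generic fibre. For the first step we must bound the support of mod $p$ cohomology in all degrees. In degree $0$, the approach of \cite{DS,Wie,KLS} is to reach several regular weights by partial Hasse invariants and $\Theta$-operators, and to intersect the corresponding crystalline loci. These operators need not be injective on higher cohomology. We show instead that $\cL^\kappa_\FF$ is a \emph{direct summand}, by way of a differential operator, of an extension of two line bundles of shifted weights (\S\ref{ss:shift}). Iterating, we reach weights whose cohomology lives in a single degree and therefore lifts to characteristic $0$. These weights are as large as about $2p$, beyond the local results of \cite{KLS}, and we intersect their crystalline loci by adding two Wach lattices (\S\ref{ss:wach}).

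The second step adapts the doubling method of \cite{Wi,CG,CS,DDW}. There one uses that a representation which is ordinary for both roots of the Hecke polynomial is unramified. Here at least one root is a non-unit, and we replace ordinarity by the existence of a crystalline period (\S\ref{ss:periods}). Such periods do not pass through arbitrary congruences. We therefore work with lattices in high weight on which $\prod_{\fp\mid p}T_\fp$ is compact, uniformly in the weight and in the Taylor--Wiles level (\S\ref{ss:lattices}).

Several other ideas are borrowed. The use of patching to spread local-global compatibility from one degree to all is due to \cite{ERX2}. The interpolation of crystalline periods is due to Kisin \cite{K1}, its use with several refinements in irregular weight appears in \cite{Jo}, and its combination with patching in \cite{BHS}. Our splitting is an instance of the translation principle; Ortiz \cite{Or} studies related weight shifting maps. Our vanishing theorem belongs to the line of \cite{LS,Al,YD,YS}.

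We do not treat primes above which the weight is parallel $1$, nor ramified $p$, so our theorems complement those of \cite{DDW}. The mod $p$ results of \cite{KLS} cover more weights than \eqref{eq:W}. We also do not prove $R=\TT$ at obstructed levels.

\subsection*{Notation}
The field $F$ has degree $d\geqslant2$ and ring of integers $\fo$. We let $\varpi$ be a uniformiser of $\cO$ and $v$ the valuation with $v(p)=1$. Both theorems may be checked after enlarging $E$, which we do freely. We write $\sigma^{+}$ and $\sigma^-$ for the composites of $\sigma\in\Sigma$ with the arithmetic Frobenius and with its inverse, and $(e_\sigma)$ for the standard basis of $\ZZ^\Sigma$. As in \cite{DS,KLS}, $\Frob_\fq$ is a geometric Frobenius and the cyclotomic character $\chi_p$ has Hodge--Tate weight $-1$.

A \emph{weight} is a pair $\mu=(\alpha,\beta)\in\ZZ^\Sigma\times\ZZ^\Sigma$. We put $\lambda(\mu)=\alpha-\beta$ and call $\mu$ \emph{paritious} if $\alpha_\sigma+\beta_\sigma$ is independent of $\sigma$. Let $R_\fp$ be the universal lifting ring of $\rhobar|_{\rG_{F_\fp}}$. By \cite{K2} it has a unique $\cO$-flat reduced quotient $R^\mu_\fp$, possibly zero, such that a map from $R_\fp$ to a finite $E$-algebra factors through $R_\fp^\mu$ exactly when the lift is crystalline with weights $\{\alpha_\sigma,\beta_\sigma\}$. We let $R_p$ and $R_p^\mu$ be the completed tensor products over $\fp\mid p$. By Fontaine--Laffaille theory \cite{FL} and \cite[Thm.~3.3.8]{K2}, $R_\fp^\kappa$ is zero or formally smooth over $\cO$ of relative dimension $4+|\Sigma_\fp\setminus J|$.

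\section{Coherent cohomology in finite characteristic}

\subsection{Automorphic bundles on Hilbert modular varieties}\label{ss:bundles}

We refer to \cite{TX,ERX1,DS,D2} for the facts recalled here. Fix a large auxiliary prime number $r$, prime to $\fn p$ and split in $F$, with $r\not\equiv\pm1\pmod p$. Let $U\subset\GL_2(\widehat\fo)$ be open and maximal at the primes dividing $pr$. Let $X$ be a smooth projective toroidal compactification over $\cO$ of the Shimura variety for $\GL_{2,F}$ of level $U\cap U(r)$. We choose it stable under $\GL_2(\fo/r)$, with simple normal crossings boundary $D$. It is the quotient of a compactified moduli scheme of polarised Hilbert--Blumenthal abelian varieties by a free action of totally positive units.

On the moduli scheme, the canonical extension of the first de Rham cohomology is a sum of rank~$2$ bundles $\cH_\sigma$, with Hodge filtrations
\[0\to\omega_\sigma\to\cH_\sigma\to\nu_\sigma\to0 .\]
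We put $\omega=\bigotimes_\sigma\omega_\sigma$ and
\[\cL^{\mu}=\bigotimes_\sigma\omega_\sigma^{\alpha_\sigma+1}\otimes\nu_\sigma^{\beta_\sigma}\qquad\text{for }\mu=(\alpha,\beta).\]
A unit $\epsilon\in\fo^\times\cap U\cap U(r)$ acts on $\cH_\sigma$ by $\sigma(\epsilon)$, and a tensor product of these bundles descends to $X$ (or to $X_\FF$) when such units act trivially on it (or on its reduction). This holds for $\cL^\mu$ if $\mu$ is paritious.

We call a coherent sheaf \emph{equivariant} if it is defined at all levels compatibly with prime-to-$p$ isogenies and is, near $D$, an automorphic vector bundle over $\cO$ or over a quotient of $\cO$. An equivariant morphism is a linear map or a logarithmic differential operator commuting with those isogenies. The order of $\GL_2(\fo/r)$ is prime to $p$, and we set
\[\RG(U,\cF)=\RG(X,\cF(-D))^{\GL_2(\fo/r)}.\]
The prime-to-$p$ Hecke algebra of $U$ acts on this complex by pull-back and trace, normalised as in \cite{DS}. Equivariant morphisms commute with the action, as one checks away from $D$, where the correspondences are \'etale. We need three further facts.

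\begin{enumerate}[(a)]
\item The Gauss--Manin connection $\nabla$ induces the Kodaira--Spencer decomposition $\Omega^1_X(\log D)=\bigoplus_\sigma\Omega_\sigma$, with $\Omega_\sigma=\omega_\sigma\otimes\nu_\sigma^{-1}$. Its $\sigma$-component $\nabla_\sigma$ preserves $\omega_\tau$ for $\tau\neq\sigma$, and induces the tautological isomorphism $\omega_\sigma\to\nu_\sigma\otimes\Omega_\sigma$.
\item Modulo $p$, Frobenius and Verschiebung give exact sequences
\begin{equation}\label{eq:conj}
0\to\nu_{\sigma^-}^{p}\to\cH_\sigma\to\omega_{\sigma^-}^{p}\to0,
\end{equation}
which extend over $D$ by the description of Tate objects. The partial Hasse invariant $\omega_\sigma\to\omega_{\sigma^-}^p$ cuts out a divisor $Z_\sigma\subset X_\FF$ disjoint from $D$. For $I\subset\Sigma$, the scheme $Z_I=\bigcap_{\sigma\in I}Z_\sigma$ is smooth of codimension $|I|$ in $Z_\emptyset=X_\FF$ \cite{GO}. The product of the partial Hasse invariants is the Hasse invariant $h$, a section of $\omega^{p-1}/p$ with $q$-expansion $1$.
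\item For paritious $\mu$ one has $\rH^j(X_\FF,\cL^\mu(-D)\otimes\omega^n)=0$ for $j>0$ and $n\gg0$. Indeed, $\omega$ is ample on the minimal compactification, and the higher direct images of $\cL^\mu(-D)$ on the latter vanish (\cite[\S4]{ERX1}, \cite[\S3]{AIP}).
\end{enumerate}

\subsection{A vanishing theorem}

\begin{prop}\label{prop:van}
Let $\mu$ be paritious and put $c_\sigma=\lambda(\mu)_\sigma-1$. If $\max|c_\sigma|<(p-1)\min|c_\sigma|$, then $\rH^j(X_\FF,\cL^\mu(-D))=0$ for $j>\#\{\sigma\mid c_\sigma<0\}$.
\end{prop}

\begin{proof}
We work over $\FF$. Put $L=\cL^\mu\otimes\Omega^d(\log D)^{-1}$ and $B=\{\sigma\mid c_{\sigma^-}<0\}$. Let $I\subset\Sigma$ and let $\cM$ be a line bundle on $Z_I$, assumed to be of the form $\cL^{\mu'}(-D)$ with $\mu'$ paritious if $I=\emptyset$. We first show, by descending induction on $I$, that
\begin{equation}\label{eq:qample}
\rH^j(Z_I,\cM\otimes L^m\otimes\omega^n)=0\quad\text{for $j>|B\setminus I|$ and $m,n\geqslant0$ with $m+n\gg0$.}
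\end{equation}
The case $I=\Sigma$ is trivial.

By \eqref{eq:conj} the bundles $\wedge^2\cH_\sigma$ are torsion, so $L=\sum c_\sigma\omega_\sigma$ in $\mathrm{Pic}(Z_I)\otimes\QQ$. In this group $p\omega_{\sigma^-}-\omega_\sigma=Z_\sigma$ for $\sigma\notin I$. For $\sigma\in I$ we have $p\omega_{\sigma^-}+\omega_\sigma=0$, because $\omega_\sigma=\nu_{\sigma^-}^p$ on $Z_\sigma$. Put $\epsilon_\sigma=1$ for $\sigma\in I$ and $\epsilon_\sigma=-1$ otherwise. The system $c_{\sigma^-}=px_\sigma+\epsilon_{\sigma^-}x_{\sigma^-}$ has a unique rational solution, which satisfies
\[\max|x_\sigma|\leqslant\frac{\max|c_\sigma|}{p-1}<\min|c_\sigma|.\]
Thus $L=\sum_{\sigma\notin I}x_\sigma Z_\sigma$, where $x_\sigma$ has the sign of $c_{\sigma^-}$. In the same way $\omega$ is a rational combination of these divisors. Hence there are integers $m_0,n_0>0$ with $L^{m_0}\simeq\omega^{n_0}(P-Q)$ on $Z_I$, where $P$ and $Q$ are effective combinations of the $Z_{I\cup\{\sigma\}}$ with $\sigma\notin B$ and $\sigma\in B$, respectively.

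Write $m=m_1+m_0i_0$ with $0\leqslant m_1<m_0$, and put $\cG_i=\cM\otimes L^{m_1+m_0i}\otimes\omega^{n+n_0(i_0-i)}$ for $0\leqslant i\leqslant i_0$. Then $\cG_{i+1}\simeq\cG_i(P-Q)$. Let $m+n$ be large and $j>|B\setminus I|$. We have $\rH^j(\cG_0)=0$, by (c) if $I=\emptyset$ and by the ampleness of $\omega$ on $Z_I$ otherwise. The sheaves $\cO_P$ and $\cO_Q$ are filtered by line bundles on smaller strata, so the induction hypothesis gives $\rH^j(\cG_i(P)|_P)=0$ and $\rH^{j-1}(\cG_i(P)|_Q)=0$ for all $i$. Therefore $\rH^j(\cG_i)=0$ implies $\rH^j(\cG_i(P))=0$, and then $\rH^j(\cG_{i+1})=0$. This proves \eqref{eq:qample}.

Next we apply the method of \cite[\S\S2, 4.2]{DI}. Let $\mathrm{Fr}$ denote Frobenius. The lift of $(X_\FF,D)$ to $W_2(\FF)$ gives a morphism $\Omega^1(\log D)[-1]\to\mathrm{Fr}_*\Omega^\bullet(\log D)$ inducing the inverse Cartier isomorphism. Its products decompose the de Rham complex as soon as the maps $\Omega^1(\log D)^{\otimes i}\to\Omega^i(\log D)$ split. They do by (a), with no condition on $d$ (compare \cite{AS}). Moreover, the inclusion $\Omega^\bullet(\log D)(-pD)\subset\Omega^\bullet(\log D)(-D)$ is a quasi-isomorphism, since only monomials in the boundary coordinates with exponents divisible by $p$ contribute to cohomology. Twisting the decomposition by $L'(-D)$, for any line bundle $L'$, we obtain
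\[\sum_{i+j=n}\dim\rH^j(\Omega^i(\log D)(-D)\otimes L')\leqslant\sum_{i+j=n}\dim\rH^j(\Omega^i(\log D)(-D)\otimes L'^{\,p}).\]
Iterating from $L'=L$ and using \eqref{eq:qample}, we see that the left hand side vanishes for $L'=L$ and $n>d+|B|$. The term $i=d$ gives the proposition.
\end{proof}

In the rest of this subsection $U=U_1(\fn)$.

\begin{lem}\label{lem:boundary}
For paritious $\mu$ one has $\rH^j(D_\FF,\cL^\mu)_\fm=0$ for all $j$.
\end{lem}

\begin{proof}
The part of $D_\FF$ above a cusp is the quotient, by a free action of a group of units $\Gamma$, of a toric boundary whose structure sheaf has cohomology $\FF$, in degree $0$. It thus contributes the cohomology of $\Gamma$ with values in a character.

Let $\fq$ be a prime with a totally positive generator congruent to $1$ modulo $pr\fn$. Each cusp has two preimages at Iwahori level $\fq$, of degrees $1$ and $\Nm(\fq)$ and with the same group $\Gamma$. On their charts, the two degeneracy maps differ by multiplication by the generator or its inverse. This fixes the cusp, commutes with $\Gamma$ and acts trivially on the coefficients. Hence $T_\fq=1+\Nm(\fq)=2$ and $S_\fq=1$ on $\rH^j(D_\FF,\cL^\mu)$. If $\fm$ occurred there, $\rhobar$ would be unipotent on the absolute Galois group of a ray class field, contrary to its absolute irreducibility.
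\end{proof}

\begin{cor}\label{cor:van}
\begin{enumerate}[(i)]
\item One has $\rH^j(U,\cL^\kappa_\FF)=0$ for $j>\ell_0$.
\item If $\mu$ is paritious and $4\leqslant|\lambda(\mu)_\sigma|\leqslant2p-4$ for all $\sigma$, then $\rH^j(U,\cL^\mu_\FF)_\fm=0$ unless $j$ is the number of negative entries of $\lambda(\mu)$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i) we have $c_\sigma=k_\sigma-2$ and $1\leqslant|c_\sigma|<p-1$. In (ii) we have $3\leqslant|c_\sigma|\leqslant2p-3$, so Proposition~\ref{prop:van} gives the vanishing above the stated degree. It also applies to the weight $(-\alpha-1,-\beta-1)$. By Serre duality, $\rH^j(X_\FF,\cL^\mu)$ then vanishes below the stated degree, and we conclude by Lemma~\ref{lem:boundary}.
\end{proof}

\subsection{Weight shifting in all degrees}\label{ss:shift}

\begin{lem}\label{lem:move}
Let $(\alpha,\beta)$ be a weight whose line bundle descends to $X_\FF$, and let $\sigma\in\Sigma$. Let $\mu$ be either $(\alpha-e_\sigma,\beta)$ or $(\alpha,\beta-e_\sigma)$, and assume that $p\nmid\lambda(\mu)_\sigma$. Then $\cL^{(\alpha,\beta)}_\FF$ is a direct summand, through equivariant morphisms, of an extension of $\cL_\FF^{\mu+(pe_{\sigma^-},0)}$ by $\cL_\FF^{\mu+(0,pe_{\sigma^-})}$.
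\end{lem}

\begin{proof}
By \eqref{eq:conj}, $\cH_\sigma\otimes\cL^\mu_\FF$ is such an extension. Units act on it as they do on $\cL_\FF^{(\alpha,\beta)}$, so it descends together with its two graded pieces. As $\cL^{(\alpha,\beta)}$ is one of the outer terms of
\[0\to\omega_\sigma\otimes\cL^\mu\to\cH_\sigma\otimes\cL^\mu\to\nu_\sigma\otimes\cL^\mu\to0,\]
it suffices to split this sequence.

Put $m=\lambda(\mu)_\sigma$. Then $\nu_\sigma\otimes\cL^\mu=\omega_\sigma^m\otimes\cM$, where $\cM$ is a product of powers of $\wedge^2\cH_\sigma$ and of $\omega_\tau,\nu_\tau$ for $\tau\neq\sigma$. By (a), $\nabla_\sigma$ acts on $\cM$. For a local generator $e$ of $\omega_\sigma$ and a section $y$ of $\cM$, set
\[\partial(e^m\otimes y)=m\,\nabla_\sigma(e)\otimes e^{m-1}\otimes y+e\otimes e^{m-1}\otimes\nabla_\sigma(y).\]
This is a section of $\cH_\sigma\otimes\omega_\sigma^{m-1}\otimes\cM\otimes\Omega_\sigma=\cH_\sigma\otimes\cL^\mu$. By the Leibniz rule it is unchanged when $(e,y)$ is replaced by $(ue,u^{-m}y)$ for a unit $u$. Hence $\partial$ is a globally defined logarithmic differential operator, and it is equivariant because $\nabla$ is. By (a), its composite with the projection to $\nu_\sigma\otimes\cL^\mu$ is multiplication by $m$. So $m^{-1}\partial$ is a splitting.
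\end{proof}

We call the two choices of $\mu$ the \emph{moves at $\sigma$ of the first and second kind}. After projection to the quotient in \eqref{eq:conj}, they give the partial Hasse invariant and the partial $\Theta$-operator. Define two finite sets of weights $\cW'$ and $\cW''$ by allowing, independently at each $\sigma$, the following components, where $a=a_\sigma$ and $b=b_\sigma$.
\[\begin{array}{|c|c|c|}
\hline
&\sigma\notin J&\sigma\in J\\ \hline
\cW'&(a+p-1,\,b)\ \text{ or }\ (a-1,\,b+p)&(a+p-1,\,b)\ \text{ or }\ (a,\,b+p-1)\\ \hline
\cW''&(a+p,\,b-1)\ \text{ or }\ (a,\,b+p-1)&(a+p-1,\,b)\ \text{ or }\ (a,\,b+p-1)\\ \hline
\end{array}\]
By \eqref{eq:W}, all of these weights satisfy the hypotheses of Corollary~\ref{cor:van}(ii).

\begin{prop}\label{prop:shift}
The sheaf $\cL^\kappa_\FF$ is obtained from the sheaves $\cL^\mu_\FF$, $\mu\in\cW'$, by successively taking equivariant extensions and direct summands. The same holds for $\cW''$.
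\end{prop}

\begin{proof}
We make exactly one move at each $\sigma$, on each of the line bundles produced so far. We begin with the $\sigma\notin J$, using the first kind for $\cW'$ and the second kind for $\cW''$. This is allowed because $p\nmid a_\sigma-b_\sigma\pm1$.

By \eqref{eq:W}, we can order $J$ so that the move at $\sigma^+$ always precedes the move at $\sigma$. When the turn of $\sigma\in J$ comes, its component is therefore $(a+p,b)$ or $(a,b+p)$, with $a=b$. We use the first kind in the former case and the second kind in the latter. This is allowed because $\lambda(\mu)_\sigma=\pm(p-1)$. The resulting weights are those in the table.
\end{proof}

\section{Wach lattices and patched Hecke algebras}

\subsection{Crystalline lifts of irregular weight}\label{ss:wach}

Fix $\fp\mid p$ and let $\sigma$ run over $\Sigma_\fp$. We use Wach modules \cite{Wa,B2}, after taking invariants under the torsion subgroup of $\mathrm{Gal}(F_\fp(\mu_{p^\infty})/F_\fp)$. If $\pi$ is the usual cyclotomic variable, the base ring becomes $\fS=\cO[[t]]$ with $t=\sum_{x\in\FF_p}(1+\pi)^{[x]}-p$. Put $\xi=p+t$, and let $\gamma$ be the element with $\chi_p(\gamma)=1+p$. Then
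\begin{equation}\label{eq:gamma}
\varphi(t)\in t\xi^{p-1}\fS,\qquad\varphi(t)\equiv t^p\ (\mathrm{mod}\ \varpi),\qquad\gamma(t)=t+\epsilon t\xi\ \text{ with }\ \epsilon\equiv-1\ (\mathrm{mod}\ (\varpi,t)).
\end{equation}
For the last formula, note that $\gamma$ is trivial on $\fS/\xi$ and that $\gamma(t)\equiv(1+p)^{p-1}t\pmod{t^2}$.

A \emph{Wach module} of rank $2$ is a family of free $\fS$-modules $\fN_\sigma$ of rank $2$ with two commuting semilinear operators. The operator $\gamma$ acts on each $\fN_\sigma$, trivially modulo $t$. The operator $\varphi$ maps $\fN_{\sigma^+}$ to $\fN_\sigma[1/\xi]$, and the span $\varphi^*\fN_{\sigma^+}$ of its image agrees with $\fN_\sigma$ after inverting $\xi$.

By \cite[\S III.4]{B2}, these objects correspond to $\cO$-lattices in two-dimensional crystalline representations of $\rG_{F_\fp}$. We index the components so that the Hodge--Tate weights $\alpha\geqslant\beta$ at $\sigma$ are the exponents of the elementary divisors at $\xi$ of $\varphi^*\fN_{\sigma^+}$ relative to $\fN_\sigma$. In particular $\xi^\alpha\fN_\sigma\subset\varphi^*\fN_{\sigma^+}\subset\xi^\beta\fN_\sigma$. The \'etale $(\varphi,\Gamma)$-module $(\fN/\varpi)[1/t]$ determines, and is determined by, the residual representation. We define Wach modules over $\fS/\varpi$ in the same way.

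Put $\Theta=t^{-1}(\gamma-1)$. By \eqref{eq:gamma} we have $\Theta(\fS)\subset\xi\fS$, so $\Theta$ induces a linear endomorphism of $L/\xi L$ for each $\Theta$-stable lattice $L$. We call its eigenvalues on $\fN_\sigma/(\varpi,t)$ the \emph{residues} of $\fN_\sigma$. This operator is the analogue for Wach modules of the integral Sen operator (see \cite{GL}).

\begin{lem}\label{lem:res}
For a Wach module over $\fS$ or $\fS/\varpi$, the residues of $\fN_\sigma$ are the classes modulo $p$ of the exponents of the elementary divisors at $\xi$ of $\varphi^*\fN_{\sigma^+}$ relative to $\fN_\sigma$.
\end{lem}

\begin{proof}
Localise at the prime $(\xi)$ and put $L=\varphi^*\fN_{\sigma^+}$. By \eqref{eq:gamma}, $\Theta$ vanishes on $L/\xi L$. Thus it acts on $\xi^{-i}L/\xi^{1-i}L$ by the scalar $((1+\epsilon t)^{-i}-1)/t$, which is congruent to $i$ modulo $(\varpi,t)$. Filter $\fN_\sigma/\xi$ by the images of $\fN_\sigma\cap\xi^{-i}L$. The $i$-th graded piece is a subquotient of $\xi^{-i}L/\xi^{1-i}L$, and its dimension is the multiplicity of $i$ as an exponent.
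\end{proof}

The next lemma is a form of Wach's comparison with Fontaine--Laffaille theory \cite{Wa}.

\begin{lem}\label{lem:lift}
A Wach module over $\fS/\varpi$ with exponents $(a_\sigma,b_\sigma)$ lifts to a Wach module over $\fS$ with the same exponents.
\end{lem}

\begin{proof}
Choose bases, and let $P=(P_\sigma)$ and $G=(G_\sigma)$ be the matrices of $\varphi$ and $\gamma$. Suppressing indices, the commutation relation reads
\begin{equation}\label{eq:comm}
G=P\varphi(G)P^{-1}\cdot P\gamma(P)^{-1}.
\end{equation}
As $a-b<p-1$, the first factor is $1$ modulo $t$, and hence so is the second. We can write
\[P=P_1\diag(t^a,t^b)\begin{pmatrix}1&0\\y&1\end{pmatrix}P_2,\qquad P_1\in\GL_2(\FF[[t]]),\quad P_2\in\GL_2(\FF),\quad y\in t\FF[[t]].\]
The condition on $P\gamma(P)^{-1}$ says that $t^{a-b+1}$ divides $\gamma(y)-y$. If $y$ had order $i<a-b$, then $\gamma(y)-y$ would have order $i+1$ by \eqref{eq:gamma}. So $t^{a-b}$ divides $y$, and after changing $P_1$ we may take $y=0$.

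Lift $P_1$ to $\fS$ and $P_2$ to $\cO$, and replace $\diag(t^a,t^b)$ by $\diag(\xi^a,\xi^b)$. The lifted $P$ still satisfies $P\gamma(P)^{-1}\equiv1\pmod t$. Since $\varphi(t)\in t\xi^{p-1}\fS$ and $a-b<p-1$, the right hand side of \eqref{eq:comm} is a contraction of $\prod_\sigma(1+t\mathrm{M}_2(\fS))$ for the $(\varpi,t)$-adic topology. Its fixed point defines the action of $\gamma$. It lifts the given action because the fixed point modulo $\varpi$ is also unique.
\end{proof}

\begin{prop}\label{prop:local}
Let $\mu'\in\cW'$ and $\mu''\in\cW''$. If $\overline\varrho:\rG_{F_\fp}\to\GL_2(\overline\FF_p)$ has crystalline lifts of weights $\mu'$ and $\mu''$, then it has one of weight $\kappa$. Moreover, as closed subsets of $\Spec R_\fp$,
\[\Spec(R_\fp^{\mu'}/\varpi)\cap\Spec(R_\fp^{\mu''}/\varpi)\subset\Spec(R_\fp^{\kappa}/\varpi).\]
\end{prop}

\begin{proof}
The two lifts give Wach modules $\fN'$ and $\fN''$ over $\FF[[t]]$ inside the same \'etale $(\varphi,\Gamma)$-module. We will show that their sum has exponents $(a_\sigma,b_\sigma)$. Write $[L:L']\in\ZZ$ for the relative length of two lattices, and abbreviate $a_\sigma,b_\sigma$ to $a,b$. The table gives
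\begin{equation}\label{eq:bounds}
t^{a+p-1}\fN'_\sigma\subset\varphi^*\fN'_{\sigma^+}\subset t^{b}\fN'_\sigma,\qquad t^{a+p}\fN''_\sigma\subset\varphi^*\fN''_{\sigma^+},
\end{equation}
and for $\sigma\in J$ the exponent $a+p$ can be replaced by $a+p-1$.

Both $[\fN'_\sigma:\varphi^*\fN'_{\sigma^+}]$ and $[\fN''_\sigma:\varphi^*\fN''_{\sigma^+}]$ equal $w+p-1$. Hence $[\fN'_\sigma:\fN''_\sigma]=p[\fN'_{\sigma^+}:\fN''_{\sigma^+}]$ for all $\sigma$, and these lengths vanish. So $\fN''_\sigma$ has elementary divisors $(t^{n_\sigma},t^{-n_\sigma})$ relative to $\fN'_\sigma$, for some $n_\sigma\geqslant0$. Applying $\varphi^*$ multiplies these exponents by $p$, and \eqref{eq:bounds} yields
\[pn_{\sigma^+}\leqslant n_\sigma+p+a-b\quad(\sigma\notin J),\qquad pn_{\sigma^+}\leqslant n_\sigma+p-1\quad(\sigma\in J).\]
As $a-b\leqslant p-5$, it follows that $n_\sigma\leqslant1$ for all $\sigma$. For $\sigma\notin J$, Lemma~\ref{lem:res} shows that the residues of $\fN'_\sigma$ are $\{a-1,b\}$, while those of $\fN''_\sigma$ are $\{a,b-1\}$. These differ modulo $p$, so $n_\sigma=1$. For $\sigma\in J$, the second inequality shows that $n_{\sigma^+}=1$ implies $n_\sigma=1$. Since $\Sigma_\fp\not\subset J$, we get $n_\sigma=1$ for all $\sigma$.

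The sum $\fN=\fN'+\fN''$ is a Wach module, and $\fN_\sigma$ has a basis $x_1,x_2$ with
\[\fN'_\sigma=\langle x_1,tx_2\rangle,\qquad\fN''_\sigma=\langle tx_1,x_2\rangle.\]
Its exponents $\alpha\geqslant\beta$ at $\sigma$ satisfy $\alpha+\beta=1+(w+p-1)-p=a+b$. As $\fN'\cap\fN''=t\fN$, we have $t^p\varphi^*\fN=\varphi^*\fN'\cap\varphi^*\fN''$. For $\sigma\in J$ this contains $t^{a+p}\fN_\sigma$ by \eqref{eq:bounds}, so $\alpha=\beta=a$. For $\sigma\notin J$ it contains $t^{a+p+1}\fN_\sigma$, so
\begin{equation}\label{eq:alpha}
(a+b)/2\leqslant\alpha\leqslant a+1.
\end{equation}

In the latter case we use residues once more. The lines $\fN'_\sigma/t\fN_\sigma$ and $\fN''_\sigma/t\fN_\sigma$ are $\Theta$-stable, say with eigenvalues $\theta_1$ and $\theta_2$. By \eqref{eq:gamma}, the residues of $\fN'_\sigma$ and $\fN''_\sigma$ are $\{\theta_1,\theta_2-1\}$ and $\{\theta_1-1,\theta_2\}$. Hence $(\theta_1,\theta_2)$ belongs both to $\{(b,a),(a-1,b+1)\}$ and to $\{(b,a),(a+1,b-1)\}$, and so equals $(b,a)$. By Lemma~\ref{lem:res}, $\alpha$ is congruent to $a$ or $b$ modulo $p$, and \eqref{eq:alpha} forces $\alpha=a$. Lemma~\ref{lem:lift} now gives the first assertion.

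For the second we use the Emerton--Gee stack. By \cite[Prop.~4.8.10, Thm.~4.8.12]{EG}, each weight $\mu$ defines a closed algebraic substack, of finite type over $\FF$, with versal ring $R_\fp^\mu/\varpi$. Its $\overline\FF_p$-points are the representations having a crystalline lift of weight $\mu$. By the first assertion, the reduced intersection of the substacks for $\mu'$ and $\mu''$ lies in the substack for $\kappa$. It remains to pull back to $R_\fp$.
\end{proof}

\subsection{Hecke algebras at Taylor--Wiles level}\label{ss:TW}

Choose sets of Taylor--Wiles primes $Q_n$, $n\geqslant1$, as in \cite[Prop.~3.2.5]{K3}. They are prime to $pr\fn$, have a common cardinality $q$, and annihilate the dual Selmer group. For $\fq\in Q_n$ we have $\Nm(\fq)\equiv1\pmod{p^n}$, and $\rhobar(\Frob_\fq)$ has distinct eigenvalues, of which we choose one, $\alpha_\fq$. Put $Q_0=\emptyset$.

Let $\Delta_n$ be the maximal $p$-quotient of $\prod_{\fq\in Q_n}(\fo/\fq)^\times$. Let $U'_n\subset U_1(\fn)$ be the subgroup of Iwahori level at $Q_n$, and let $U_n$ be the kernel of the map $U_n'\to\Delta_n$ given by the ratio of the diagonal entries. Fix surjections $S_\infty=\cO[[\ZZ_p^q]]\twoheadrightarrow\cO[\Delta_n]$, and let $\fa\subset S_\infty$ be the augmentation ideal. Let $\HH_n\subset\HH$ be obtained by omitting $T_\fq$ for $\fq\in Q_n$. A subscript $\fm_n$ denotes localisation at $\fm\cap\HH_n$ and at the $U_\fq-\alpha_\fq$ for $\fq\in Q_n$.

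\begin{lem}\label{lem:control}
For an equivariant sheaf $\cF$, the complex $C_n(\cF)=\RG(U_n,\cF)_{\fm_n}$ is perfect over $\cO[\Delta_n]$, and $C_n(\cF)\otimes^{\mathrm L}_{\cO[\Delta_n]}\cO\simeq C_0(\cF)$, compatibly with $\HH_n$.
\end{lem}

\begin{proof}
This is standard (see \cite{CG,KT} and \cite[\S5]{ERX2}). Unipotent elements of $U'_n$ lie in $U_n$, so with the pulled back cone decomposition the $\Delta_n$-covering is \'etale also along the boundary. This gives perfectness and identifies the left hand side with $\RG(U'_n,\cF)_{\fm_n}$.

We compare the latter with $C_0(\cF)$ modulo $\varpi$, one prime $\fq$ at a time. The Iwahori--Hecke algebra is then $\FF[\ZZ^2\rtimes\ZZ/2]$. As $p\nmid\Nm(\fq)+1$, cohomology at maximal level is the space of $\ZZ/2$-invariants. The eigenvalues of $\rhobar(\Frob_\fq)$ are distinct, so $\ZZ/2$ exchanges the two relevant generalised eigenspaces of $\ZZ^2$, and the invariants project isomorphically onto each.
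\end{proof}

Let $R_n$ classify the deformations of $\rhobar$ which are unramified outside $\fn pQ_n$ and have determinant unramified at $Q_n$. Inertia at $Q_n$ makes it an $\cO[\Delta_n]$-algebra with $R_n/\fa=R_0$. Traces and determinants give a surjection $\HH_n\twoheadrightarrow R_n$. We fix universal lifts, and hence maps $R_p\to R_n$, compatibly with $R_n\to R_0$.

Put $\kappa_j=(a+j(p-1),b)$ and $\cL_j=\cL^{\kappa_j}=\cL^\kappa\otimes\omega^{j(p-1)}$. By (c) there is $j_0\geqslant1$ such that $C_0(\cL_j/\varpi)$ has no higher cohomology for $j\geqslant j_0$.

Let $\mu$ belong to $\cW'\cup\cW''$, or let $\mu=\kappa_j$ with $j\geqslant j_0$. By Corollary~\ref{cor:van} and Lemma~\ref{lem:control}, $C_n(\cL^\mu)$ is a free $\cO[\Delta_n]$-module placed in one degree. Its generic fibre consists of interior classes and is non-Eisenstein. By \cite{Ha} it is therefore a sum of eigenspaces for $\HH_n$ belonging to cuspidal representations which are discrete series at infinity. Their Galois representations are crystalline of weight $\mu$ and satisfy local-global compatibility (see \cite{Sk} and the references there). Consequently
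\begin{equation}\label{eq:regular}
\text{$\HH_n$ and $\Delta_n$ act on $C_n(\cL^\mu)$ through $R_n\otimes_{R_p}R_p^\mu$.}
\end{equation}
Multiplication by $h^{p^m}$ is well defined modulo $p^m$ and injective on $\rH^0$. It follows that $R_n$ also acts on
\[M_n=\rH^0(C_n(\cL^\kappa)\otimes^{\mathrm L} E/\cO)^\vee,\]
where $\vee$ is the Pontryagin dual. For $n=0$ this is the construction of $\rho_\fm$.

We next recall the operators at $p$ from \cite{D1,D2}. A cuspform $f$ of weight $\kappa_j$, $j\geqslant0$, with arbitrary coefficients is determined by its normalised adelic Fourier coefficients $c(y,f)$. These are indexed by finite ideles $y$, and vanish unless $y$ is integral. Let $p_\fp$ be the idele equal to $p$ at $\fp$ and to $1$ elsewhere. There is an operator $T_\fp$ on such forms, commuting with all other Hecke operators, such that
\begin{equation}\label{eq:Tp}
c(y,T_\fp f)=c(yp_\fp,f)+c(yp_\fp^{-1},\delta_\fp f)\qquad\text{for integral }y.
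\end{equation}
In characteristic $0$ it is the double coset operator divided by $\prod_{\sigma\in\Sigma_\fp}p^{b_\sigma}$. The operator $\delta_\fp$ is $\prod_{\sigma\in\Sigma_\fp}p^{\lambda(\kappa_j)_\sigma}$ times an invertible central prime-to-$p$ Hecke operator.

Let $\tT_n\subset\End(M_n)$ be generated by $R_n$, the $T_\fp$, and the $U_\fq$ for $\fq\mid\fn Q_n$. Every coefficient $c(y,f)$ has the form $c(1,Tf)$ for an operator $T\in\tT_n$ independent of $f$. Hence
\begin{equation}\label{eq:cyclic}
\text{$M_n$ is free of rank $1$ over $\tT_n$, with generator $c(1,\cdot)$.}
\end{equation}

Let $\eta_\fp$ be the crystalline character of $\rG_{F_\fp}$ with weights $b_\sigma$ on which $\varphi^{[F_\fp:\QQ_p]}$ acts by $\prod_{\sigma\in\Sigma_\fp}p^{b_\sigma}$. The \emph{normalised crystalline Frobenius} $\Phi$ of a representation $\varrho$ is $\varphi^{[F_\fp:\QQ_p]}$ acting on $\bD_\cris(\varrho\otimes\eta_\fp^{-1})_{\sigma_0}$, for a fixed $\sigma_0\in\Sigma_\fp$. In weight $\kappa_j$ its trace and determinant are elements of $R_\fp^{\kappa_j}[1/p]$ by \cite[Thm.~2.5.5]{K2}. By local-global compatibility,
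\begin{equation}\label{eq:trace}
\text{for $j\geqslant j_0$, the elements $\mathrm{tr}\,\Phi$ and $\det\Phi$ act on $C_n(\cL_j)[1/p]$ as $T_\fp$ and $\delta_\fp$.}
\end{equation}

\subsection{Patching}

We use ultraproducts, following \cite[\S9]{Sch}. Fix a non-principal ultrafilter on the positive integers. The words `almost all', and all limits over $n$ or $m$, refer to it.

Represent each $C_n(\cF)$ by a minimal complex of free modules. By Lemma~\ref{lem:control} the ranks do not depend on $n$. Taking the ultraproduct modulo each power of the maximal ideal of $S_\infty$, and then the inverse limit, we obtain a minimal perfect $S_\infty$-complex $C_\infty(\cF)$ with $C_\infty(\cF)/\fa=C_0(\cF)$. Sequences of morphisms and of homotopies patch in the same way. Thus $C_\infty$ is functorial up to homotopy for equivariant morphisms, turns short exact sequences into triangles, and carries an action of $\bH=S_\infty\otimes_\cO\prod_n\HH_n$.

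The rings $R_n$ have bounded embedding dimension, and patch to a complete Noetherian local $S_\infty$-algebra $\bR$ with $\bR/\fa=R_0$. It is a quotient of $\bH$ and an $R_p$-algebra, and we put $\bR^\mu=\bR\otimes_{R_p}R^\mu_p$. The modules $M_n$ patch to
\[M_\infty=\rH_0(P_\infty),\qquad\text{where }P_\infty=\Hom_{S_\infty}(C_\infty(\cL^\kappa),S_\infty).\]
By \eqref{eq:cyclic}, $M_\infty$ is free of rank $1$ over the $\bR$-algebra $\tT_\infty$ obtained by patching the $\tT_n$, and $\tT_\infty/\fa=\tT_0$.

Let $\psi$ be the product of $\chi_p^{-w}$ with the Teichm\"uller lift of $\chi_p^w\det\rhobar$. Let $Z$ be the (finite) Galois group of the maximal abelian $p$-extension of $F$ unramified outside $S$. The determinant of a deformation of weight $\kappa$ classified by $R_n$ is $\psi$ times a character of $Z$. Twisting by the square root of that character gives
\begin{equation}\label{eq:det}
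\bR^\kappa=\bR^{\kappa,\psi}\otimes_\cO\cO[Z],
\end{equation}
where $\bR^{\kappa,\psi}$ is the quotient with determinant $\psi$. Let $n_S$ be the number of primes dividing $\fn p$.

\begin{lem}\label{lem:dim}
Suppose that $\bR^\kappa\neq0$. Then a power series ring over $\bR^{\kappa,\psi}$ in $4n_S-1$ variables is a quotient of a complete local $\cO$-algebra $R_\infty$ with $\dim R_\infty/\varpi=4n_S-1+q-\ell_0$. In particular $\dim\bR^\kappa/\varpi\leqslant q-\ell_0$. Under the hypothesis of Theorem~\ref{thm:RT}, $R_\infty$ is formally smooth over $\cO$.
\end{lem}

\begin{proof}
Framing at the primes dividing $\fn p$ adds $4n_S-1$ variables. By the choice of $Q_n$, the framed ring is generated by $q+n_S-1-d$ elements over the completed tensor product $R^{\mathrm{loc}}$ of the local lifting rings with determinant $\psi$ \cite[Prop.~3.2.5]{K3}. Let $R_\infty$ be the corresponding power series ring over $R^{\mathrm{loc}}$. The factor at $\fp$ is formally smooth of relative dimension $3+|\Sigma_\fp\setminus J|$. The factor at $\fq\in S$ is flat of relative dimension $3$ \cite[Thm.~2.5]{Sh}, and is formally smooth if $\rH^2(\rG_{F_\fq},\ad\rhobar)=0$. So $\dim R^{\mathrm{loc}}/\varpi=3n_S+d-\ell_0$.
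\end{proof}

From now on we assume, as in Theorem~\ref{thm:main}, that $C_0(\cL^\kappa)\neq0$.

\begin{prop}\label{prop:CM}
The complex $P_\infty$ is a minimal free resolution of $M_\infty$, of length exactly $\ell_0$. The module $M_\infty$ is $\cO$-flat and has depth $1+q-\ell_0$.
\end{prop}

\begin{proof}
Write $\Supp(\cF)\subset\Spec\bH$ for the support of $\rH^*(C_\infty(\cF))$. By \eqref{eq:regular} we have $\Supp(\cL_\FF^\mu)\subset\Spec\bR^\mu/\varpi$ for $\mu\in\cW'\cup\cW''$. Propositions~\ref{prop:shift} and~\ref{prop:local} therefore give
\[\Supp(\cL^\kappa_\FF)\subset\bigcup_{\mu'\in\cW',\ \mu''\in\cW''}\Spec(\bR^{\mu'}/\varpi)\cap\Spec(\bR^{\mu''}/\varpi)\subset\Spec(\bR^\kappa/\varpi).\]
By Lemma~\ref{lem:dim}, the support of $P_\infty/\varpi$ has codimension at least $\ell_0$ in $\Spec S_\infty/\varpi$. By Corollary~\ref{cor:van}(i), this non-zero complex of free modules lies in degrees $0,\dots,\ell_0$. A complex with these two properties over a regular local ring resolves its $\rH_0$, which has projective dimension $\ell_0$ \cite[Lem.~6.2]{CG}. Nakayama's lemma now shows that $P_\infty$ is a resolution. The vanishing of $\rH_1(P_\infty/\varpi)$ gives flatness, and the Auslander--Buchsbaum formula gives the depth.
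\end{proof}

\section{Doubling for crystalline periods}

\subsection{Crystalline periods in families}\label{ss:periods}

Fix $\fp\mid p$. For a $p$-adic representation $\varrho$ of $\rG_{F_\fp}$, let $\bD^+(\varrho)$ be the $\sigma_0$-component of the $\Gamma$-invariants in the $(\varphi,\Gamma)$-module $\bD^\dagger_{\mathrm{rig}}(\varrho\otimes\eta_\fp^{-1})$. By \cite{B1} it is a $\Phi$-stable subspace of $\bD_\cris(\varrho\otimes\eta_\fp^{-1})_{\sigma_0}$, with equality if $\varrho\otimes\eta_\fp^{-1}$ is crystalline with non-negative weights.

Let $\fX_\fp$ be the rigid generic fibre of $R_\fp$, and let $u$ be the coordinate on $\GG_m$. The eigenspace $\bD^+(\varrho)^{\Phi=u}$ is the $\rH^0$ of an unramified twist of the above $(\varphi,\Gamma)$-module. By \cite[\S4.4]{KPX}, the cohomology of this family over $\fX_\fp\times\GG_m$ is locally computed by a complex of finite projective modules in degrees $0,1,2$, compatibly with base change. Let $\cQ$ be the cokernel of the transpose of the first differential. For a point $(\varrho_B,u)$ with values in a finite $E$-algebra $B$, and a finite $B$-module $M$, we then have
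\begin{equation}\label{eq:Q}
\Hom_B(\cQ_B,M)=\bD^+(\varrho_B\otimes_BM)^{\Phi=u}.
\end{equation}
Let $\cI_\fp$ be the zeroth Fitting ideal of the coherent sheaf $\cQ$.

\begin{lem}\label{lem:doubling}
\begin{enumerate}[(i)]
\item If $\varrho_B$ is crystalline of weight $\kappa_j$ and $\det(u-\Phi)=0$, then $\cI_\fp B=0$.
\item Let $A$ be a finite local $E$-algebra, let $\varrho_A\in\fX_\fp(A)$, and let $P\in A[u]$ be monic of degree $2$ with $P(0)\in A^\times$. If $\cI_\fp$ vanishes in $A[u]/(P)$, then $\varrho_A$ is crystalline and $\det(u-\Phi)=P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Here $\bD^+(\varrho_B)$ is free of rank $2$ and $\bD^+(\varrho_B\otimes_BM)=\bD^+(\varrho_B)\otimes_BM$. By \eqref{eq:Q}, $\cQ_B$ is the cokernel of the transpose of $u-\Phi$.

(ii) The functor $M\mapsto\bD^+(\varrho_A\otimes_AM)$ on finite $A$-modules is left exact, so it is represented by a finite $A$-module $Y$. We let $u$ act on $Y$ through $\Phi$. Taking $M$ to be the residue field shows that $Y$ is generated by two elements over $A$. By \eqref{eq:Q} we have $\cQ_{A[u]/(P)}=Y/PY$. The hypothesis therefore says that the Fitting ideal of $Y$ over $A[u]$ lies in $(P)$.

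Choose a surjection $A^2\to Y$ and a matrix $\widetilde\Phi\in\mathrm{M}_2(A)$ lifting $\Phi$. As an $A[u]$-module, $Y$ is presented by the columns of $u-\widetilde\Phi$ together with the vectors $(y_1,y_2)$ in the kernel of the surjection. Pairing such a vector with either column gives a minor of the form $\pm y_iu+\text{constant}$. A multiple of $P$ of degree at most $1$ is zero, so $y_1=y_2=0$. Thus $Y$ is free of rank $2$, and the remaining minor $\det(u-\widetilde\Phi)$ equals $P$. Finally, $\bD^+(\varrho_A)=\Hom_A(Y,A)$ has $E$-dimension $2\dim_EA$, so $\varrho_A$ is crystalline.
\end{proof}

\subsection{Lattices in high weight}\label{ss:lattices}

For $s\in\cO$ with $0<v(s)\leqslant\frac12$, let $\cJ_s=(s,\tilde h)\subset\cO_X$, where $\tilde h$ is any local lift of the Hasse invariant. For $j_0\leqslant j\leqslant N$ consider the equivariant sheaf
\[\cF_{N,j}(s)=\cJ_s^{N-j}\cL_N,\qquad\text{and put }\cF_N(s)=\cF_{N,j_0}(s).\]
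As $(s,\tilde h)$ is a regular sequence, $\cJ_s^{i+1}\cap(s)=s\cJ_s^{i}$. Division by $h^{N-j}$ thus gives exact sequences
\begin{equation}\label{eq:filt}
0\to\cF_{N,j+1}(s)\xrightarrow{\ s\ }\cF_{N,j}(s)\to\cL_j/s\to0\qquad(j<N).
\end{equation}
By the choice of $j_0$ and Lemma~\ref{lem:control}, each $C_n(\cF_{N,j}(s))$ is a free $\cO[\Delta_n]$-module in degree $0$. It is a lattice in $C_n(\cL_N)[1/p]$.

\begin{lem}\label{lem:bounded}
There are constants $c\in\ZZ_{\geqslant0}$ and $\varepsilon>0$, independent of $n$, $N$ and $s$, such that each $p^cT_\fp$ preserves $C_n(\cF_N(s))$, and
\[p^c\prod_{\fp\mid p}T_\fp\ \text{ maps }\ C_n(\cF_N(s))\ \text{ into }\ C_n(\cF_N(s'))\quad\text{if }\ 0<v(s')\leqslant\min\big(\tfrac12,(1+\varepsilon)v(s)\big).\]
\end{lem}

\begin{proof}
For a point $\cA$ of the moduli scheme over $\overline\ZZ_p$, put $e(\cA)=\min(1,v(\tilde h(\cA)))$. The powers of $\cJ_s$ are integrally closed. Indeed they are unmixed, and at the generic point of $Z_\sigma$ they are ideals of a monomial valuation in the regular parameters $\varpi,\tilde h$. Hence a form $g\in C_n(\cL_N)[1/p]$ lies in $C_n(\cF_N(s))$ if and only if
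\[v(g(\cA))\geqslant(N-j_0)\min(v(s),e(\cA))\quad\text{for all }\cA.\]

Up to an invertible prime-to-$p$ operator and a fixed power of $p$, $(T_\fp g)(\cA)$ is the sum of the pull-backs of $g(\cA')$ under the isogenies $\cA\to\cA'$ whose generic kernel is isomorphic to $\fo/\fp$. The same holds for $\prod_\fp T_\fp$ with $\fo/p$. Let $\Delta$ be the determinant of such an isogeny on invariant differentials, and let $\theta=v(\Delta)$. Pull-back on $\cL_N=\cL^\kappa\otimes\omega^{N(p-1)}$ has valuation at least $N(p-1)\theta$ minus a constant depending only on $\kappa$. So it is enough to bound from below the quantity
\[\vartheta=\min(v(s),e(\cA'))+(p-1)\theta.\]

Isogenies commute with Verschiebung, whence $\Delta\, h(\cA)\equiv\Delta^ph(\cA')\pmod p$. It follows that $e(\cA')+(p-1)\theta\geqslant\min(e(\cA),1-\theta)$. Treating the cases $\theta\leqslant\frac12$ and $\theta>\frac12$ separately, we obtain
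\[\vartheta\geqslant\min\big(e(\cA),\ \tfrac12,\ v(s)+(p-1)\theta\big)\geqslant\min(e(\cA),v(s)).\]
This proves the first assertion.

Now consider isogenies of type $\fo/p$. In characteristic $p$, if $\Delta\neq0$ then the kernel is \'etale of order $p^d$, so $\cA$ is ordinary. By the Nullstellensatz on the moduli scheme of such isogenies, a fixed power of $\Delta$ lies in $(p,\tilde h)$. Thus $\theta\geqslant\varepsilon e(\cA)$ for some $\varepsilon>0$, which does not involve the level structure. If $e(\cA)\leqslant v(s)$ then $\vartheta\geqslant e(\cA)$, and otherwise $\theta\geqslant\varepsilon v(s)$. In both cases $\vartheta\geqslant\min(e(\cA),v(s'))$.
\end{proof}

After enlarging $E$, we fix $s$ with $v(s)=\frac14$, and $s'$ as in the lemma with $v(s')>\frac14$. Let $x:\tT_\infty\to A$ be a homomorphism to a finite local $E$-algebra. Its image $A^\circ$ is finite and flat over $\cO$. For an equivariant sheaf $\cF$ put
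\[W(\cF)=\rH^0(C_\infty(\cF)\otimes_{S_\infty}A^\circ),\qquad\Lambda_N(s)=W(\cF_N(s)).\]
If $\cF$ is $\cO$-flat, then $C_\infty(\cF)$ lies in non-negative degrees. So $W$ is left exact on such sheaves and takes torsion-free values. In particular $\Lambda_N(s)$, $\Lambda_N(s')$ and $\Lambda_N(s^2)$ are $\bR$-stable lattices in $W(\cL_N)[1/p]$. The inclusions of Lemma~\ref{lem:bounded} hold for them too, since they are uniform in $n$.

\begin{lem}\label{lem:compact}
For each $i$, the length of the image of $\Lambda_N(s')$ in $\Lambda_N(s)/\varpi^i$ is bounded independently of~$N$.
\end{lem}

\begin{proof}
Choose $j$ such that $\varpi^i$ divides $(s'/s)^{j-j_0}$, and let $N\geqslant j$. The subsheaf $s'^{\,j-j_0}\cF_{N,j}(s')$ of $\cF_N(s')$ is contained in $\varpi^i\cF_N(s)$. By \eqref{eq:filt}, the quotient of $\cF_N(s')$ by it is filtered by $\cL_{j_0}/s',\dots,\cL_{j-1}/s'$. The sum of the lengths of $W$ on these sheaves is the required bound.
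\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{prop:cris}
For each $\fp\mid p$, the representation $\varrho_\fp:\rG_{F_\fp}\to\GL_2(A)$ defined by $x$ is crystalline of weight $\kappa$, and $\det(u-\Phi)$ equals $P_\fp(u)=u^2-x(T_\fp)u+x(\delta_\fp)$.
\end{prop}

\begin{proof}
Let $B=A[u_\fp]_{\fp\mid p}/(P_\fp(u_\fp))_{\fp\mid p}$. The $u_\fp$ are units in $B$, so they define together with $x$ a $B$-point of $\prod_\fp(\fX_\fp\times\GG_m)$. We will show that every $\cI_\fp$ vanishes in $B$. After extending scalars, we may assume that all residue fields of $B$ equal $E$.

\emph{Step 1: approximate eigenvectors.} Since $M_\infty=\tT_\infty\cdot c(1,\cdot)$, the map $x$ defines an element $f$ of $W(\cL^\kappa)=\Hom_{S_\infty}(M_\infty,A^\circ)$. It satisfies $c(1,f)=1$ and $Tf=x(T)f$ for $T\in\tT_\infty$.

Let $m$ be large and $N=p^m$. For $i\geqslant1$, the element $\binom Ni(p/s^2)^i$ has valuation at least $m-v(i)+i/2\geqslant m$. Hence the $N$-th powers of two local lifts of $h$ agree modulo $p^m\cJ_{s^2}^N$. They define an equivariant map $\cL^\kappa\to\cF_N(s^2)/p^m$. We have $W(\cF_N(s^2)/p^m)=\Lambda_N(s^2)/p^m$, so the image of $f$ lifts to some $g_m\in\Lambda_N(s^2)$.

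The class of $g_m$ in $W(\cL_N)/p^m$ is $h^Nf$. On forms of weight $\kappa_N$ modulo $p^m$, the second term of \eqref{eq:Tp} vanishes. Comparing Fourier coefficients at each level $U_n$, we obtain the identity
\[T_\fp^2h^N-T_\fp h^NT_\fp+h^N\delta_\fp=0\]
on forms of weight $\kappa$ with coefficients killed by $p^m$. We also obtain
\begin{equation}\label{eq:coeff}
c\Big(1,\prod_{\fp\in I}T_\fp\,g_m\Big)\equiv\prod_{\fp\in I}x(T_\fp)\pmod{p^m}
\end{equation}
for every set $I$ of primes above $p$. By the identity and Lemma~\ref{lem:bounded}, the vectors $p^{2c}P_\fp(T_\fp)g_m$, as well as $(y-x(y))g_m$ for $y\in R_p$, lie in
\[\Lambda_N(s^2)\cap p^mW(\cL_N)\subset s^{2m}\Lambda_N(s).\]
This inclusion follows, by left exactness, from $\cJ_{s^2}^i\cap(s^{4m})=s^{4m}\cJ_{s^2}^{i-2m}\subset s^{2m}\cJ_s^i$ with $i=N-j_0$.

\emph{Step 2: an exact eigenvector.} Let $V_m=W(\cL_N)[1/p]$, normed with unit ball $\Lambda_N(s)$. Let $\bV$ be the Banach ultraproduct of the $V_m$, that is, the space of bounded sequences modulo those of limit zero. A bounded sequence of operators defines an operator on $\bV$, whose norm is the limit of the norms. So $A$, $R_p$ and the $T_\fp$ act on $\bV$, and $c(1,\cdot)$ defines an $A$-linear map $\bV\to A$. By Lemmas~\ref{lem:bounded} and~\ref{lem:compact}, the operator $\prod_\fp T_\fp$ on $\bV$ is compact.

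By Step 1, the vector $g=(g_m)$ is killed by $P_\fp(T_\fp)$ and by $y-x(y)$ for $y\in R_p$. Put
\[g'=\prod_{\fp\mid p}\big(T_\fp+u_\fp-x(T_\fp)\big)g\in\bV\otimes_AB.\]
Then $T_\fp g'=u_\fp g'$ and $yg'=x(y)g'$. By \eqref{eq:coeff}, $c(1,g')=\prod_\fp u_\fp$ is a unit of $B$.

Choose topological generators $y_i$ in the maximal ideal of $R_p$. Together with the $u_\fp$, they are coordinates on $\prod_\fp(\fX_\fp\times\GG_m)$. We let polynomials in these coordinates act on $\bV$, with $u_\fp$ acting as $T_\fp$. Let $B_z$ be a local factor of $B$, centred at the point $z$, and let $\bV_z$ be the generalised eigenspace at $z$. The component of $g'$ in $\bV\otimes_AB_z$ lies in $\bV_z\otimes_AB_z$, and $c(1,\cdot)$ sends it to a unit. Hence $\bV_z\neq0$, and
\begin{equation}\label{eq:kills}
\text{every polynomial which annihilates $\bV_z$ vanishes in $B_z$.}
\end{equation}

\emph{Step 3: comparison with regular weights.} Since $\prod_\fp u_\fp(z)\neq0$, Riesz theory \cite[Prop.~12]{Se} shows that $\bV_z$ is finite dimensional. It is the image of a projector $\Pi$ which is a norm limit of polynomials in the $y_i$ and $T_\fp$. A polynomial sufficiently close to $\Pi$ is nearly idempotent on almost all $V_m$. The iteration $Y\mapsto3Y^2-2Y^3$ then converges uniformly to bounded idempotents $\Pi_m$, which lie in the algebra generated by these operators on $V_m$. Their ultraproduct is an idempotent commuting with $\Pi$ and at distance less than $1$ from it, so it equals $\Pi$.

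Let $B_m$ be the finite $E$-algebra generated by $R_p$ and the $T_\fp$, $\delta_\fp$ on $\Pi_mV_m$. For almost all $m$ it is non-zero, and $T_\fp$ is invertible in it with uniformly bounded inverse, because this is so on $\bV_z$. The norm of $\delta_\fp$ on $V_m$ tends to $0$. By Hensel's lemma, $u^2-T_\fp u+\delta_\fp$ has a root $u_{\fp,m}\in B_m^\times$ with $\|u_{\fp,m}-T_\fp\|\to0$. Statements \eqref{eq:regular} and \eqref{eq:trace} pass to the patched modules; for the latter, note that the denominators of $\mathrm{tr}\,\Phi$ and $\det\Phi$ do not depend on $n$. By Lemma~\ref{lem:doubling}(i), every $\cI_\fp$ therefore vanishes at the $B_m$-point $z_m=(y_i,u_{\fp,m})$.

Choose $i_0$ such that all monomials of degree $i_0$ in the coordinates centred at $z$ annihilate $\bV_z$. The largest norm $\varepsilon_m$ of these monomials at $z_m$ tends to $0$. A monomial of degree $i$ has norm at most $C\varepsilon_m^{\lfloor i/i_0\rfloor}$ at $z_m$, with $C$ independent of $m$ and $i$. Let $\Psi$ be a convergent power series centred at $z$ which represents a germ of $\cI_\fp$, and let $\Psi_0$ be its truncation in degrees less than $i_0$. By the estimate, for almost all $m$ the series $\Psi(z_m)$ converges, necessarily to $0$, and $\|\Psi(z_m)-\Psi_0(z_m)\|\to0$. So $\Psi_0$ annihilates $\bV_z$. By \eqref{eq:kills}, $\Psi$ vanishes in $B_z$.

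Thus $\cI_\fp B=0$. As $A[u_\fp]/(P_\fp)$ embeds in $B$, Lemma~\ref{lem:doubling}(ii) shows that $\varrho_\fp$ is crystalline with $\det(u-\Phi)=P_\fp$. Finally, the closed points underlying $z_m$ tend to $z$ and have Hodge--Tate weights $\{a_\sigma+p^m(p-1),b_\sigma\}$. The Sen polynomial is analytic on $\fX_\fp$, so $\varrho_\fp$ has weights $\{a_\sigma,b_\sigma\}$.
\end{proof}

\subsection{Proof of the main theorem}

The dimension of $\rH^j(U_1(\fn),\cL_\FF^\kappa)_\fm$ is the rank of the $j$-th term of $P_\infty$. So part (i) of Theorem~\ref{thm:main} follows from Proposition~\ref{prop:CM}.

By the same proposition, the endomorphisms of $P_\infty$ up to homotopy form the ring $\End_{S_\infty}(M_\infty)$. In particular $\tT_\infty$ acts $S_\infty$-linearly on $P_\infty$ up to homotopy. Let $T\in\HH$ have image zero in $\TT_\fm$. It belongs to $\HH_n$ for large $n$, and so defines an element of $\tT_\infty$. This element lies in $\fa\tT_\infty$, because $\tT_\infty/\fa=\tT_0$. Hence $T$ is null-homotopic on $P_\infty/\fa$, which is the dual of $C_0(\cL^\kappa)$. This proves (ii).

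The ring $\tT_\infty\simeq M_\infty$ is $\cO$-flat by Proposition~\ref{prop:CM}. It therefore embeds in the product of the local Artinian quotients $A$ of $\tT_\infty[1/p]$, which are finite $E$-algebras. By Proposition~\ref{prop:cris}, the map $R_\fp\to\tT_\infty$ factors through $R_\fp^\kappa$. The function $\mathrm{tr}\,\Phi\in R_\fp^\kappa[1/p]$ takes integral values, so it lies in the formally smooth ring $R_\fp^\kappa$, and by the same proposition it maps to $T_\fp$. Reducing modulo $\fa$ gives (iii), since $\TT_\fm\subset\tT_0$. \qed

\subsection{The $R=\TT$ theorem}

We now prove Theorem~\ref{thm:RT}. We have just seen that $M_\infty$ is an $\bR^\kappa$-module. The hypothesis at $\fq\in S$ implies $\Nm(\fq)\not\equiv1\pmod p$, so $Z$ is the $p$-part of the class group of $F$.

The decomposition of the Hilbert modular variety by polarisation classes grades all spaces of cuspforms by $Z$. With a suitable sign convention, $T_\fq$ has degree $[\fq]$ and $S_\fq$ has degree $[\fq]^2$. Localisation at $\fm_n$ respects the grading. Indeed, in a commutative finite $\cO$-algebra graded by the $p$-group $Z$, every $|Z|$-th power has trivial degree modulo $p$, and hence every idempotent has trivial degree. So $M_\infty$ is graded; let $M_\infty^1$ be its part of trivial degree.

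In the decomposition \eqref{eq:det}, an element $[\fq]\in Z$ acts as a scalar multiple of $S_\fq$, and so has degree $[\fq]^2$. At each level, the factor with fixed determinant is generated by the elements $T_\fq[\fq]^{-1/2}$, which have trivial degree. Since $p$ is odd, it follows that $M_\infty^1$ is an $\bR^{\kappa,\psi}$-module and that
\[M_\infty=M_\infty^1\otimes_\cO\cO[Z].\]

By Proposition~\ref{prop:CM}, $M_\infty^1$ has depth $1+q-\ell_0$. After adjoining the $4n_S-1$ framing variables, it becomes a maximal Cohen--Macaulay module over the regular ring $R_\infty$ of Lemma~\ref{lem:dim}, and so is free. Therefore $M_\infty^1$ is free over $\bR^{\kappa,\psi}$, and $M_\infty$ is free over $\bR^\kappa$. Reducing modulo $\fa$, we find that $S_\kappa(\fn,E/\cO)_\fm^\vee$ is a non-zero free module over $\bR^\kappa/\fa=R^{S,\kappa}_{\rhobar}$. This ring acts through its quotient $\TT_\fm$, so the two rings coincide. \qed

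\end{document}
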